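\documentclass[a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Hole probabilities of planar Coulomb gases:\\ the surface term for $0<\beta<2$}
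\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a two-dimensional Coulomb gas of $n$ points at any inverse temperature $\beta\in(0,2)$, and a smooth Jordan domain $U$ inside the droplet. We prove that $U$ is empty with probability
$\exp(C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+O(n^{1/2-\delta}))$ for some $\delta>0$.
No symmetry is required of $U$ or of the potential. The coefficients are explicit up to two constants that depend only on $\beta$. The coefficient $C_3$ involves the entropy of a balayage measure, and $C_4$ is a multiple of the length of $\partial U$ in the metric defined by the equilibrium density. The leading term is due to Charlier, and the next three are of the form he predicted.
\end{abstract}

\section{Introduction}

Given $Q:\C\to\R\cup\{+\infty\}$ and $\beta>0$, let $z_1,\dots,z_n\in\C$ be random points whose law is proportional to
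\begin{align}\label{gas}
\prod_{1\le j<k\le n}|z_j-z_k|^\beta\prod_{j=1}^ne^{-n\frac\beta2Q(z_j)}d^2z_j .
\end{align}
For large $n$ the points are distributed according to an equilibrium measure $\mu$, with support $S$. This paper is about the probability $\mathcal P_n$ that an open set $U\subset S$ contains none of them. Two kinds of results are available.
\begin{itemize}
\item At leading order, Charlier \cite{C2023} proved that $\log\mathcal P_n=C_1n^2+o(n^2)$ for all $\beta>0$ and for wide classes of $Q$ and $U$, and expressed $C_1$ through the balayage of $\mu|_U$ onto $\partial U$. This extended results of Adhikari and Reddy \cite{AR,A} on radial potentials.
\item If $\beta=2$ and both $Q$ and $U$ are rotation-invariant, then $\mathcal P_n$ is a product of one-dimensional integrals, and
\begin{align}\label{conj}
\log\mathcal P_n=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+C_6+\mathcal F_n+o(1)
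\end{align}
with $\mathcal F_n$ bounded. See \cite{C2021} for Mittag-Leffler potentials and \cite{Noda} for general radial potentials, and also \cite{AFLS}.
\end{itemize}
It is predicted in \cite{C2023} that \eqref{conj} remains valid without symmetry. We establish its first four terms, with a power saving in the error, for every $\beta\in(0,2)$ and for smooth holes of arbitrary shape. In this range the gas has no determinantal structure, and we know of no earlier result on the term $C_4\sqrt n$, even for a disk and $Q(z)=|z|^2$.

\subsection{Potential theoretic background}
We use the following facts from \cite{SaTo}. Call $Q$ \emph{admissible} if it is lower semi-continuous, finite on a set of positive capacity, and $Q(z)-(2+\epsilon)\log|z|\to+\infty$ as $z\to\infty$ for some $\epsilon>0$. Then $\mu$ exists and $S$ is compact. For a suitable constant $F$, the subharmonic function $\check Q(z)=2\int\log|z-x|\,d\mu(x)+F$ satisfies $\check Q\le Q$ quasi-everywhere. If $Q$ is continuous near $S$, then $\check Q$ is continuous and equals $Q$ on $S$. On open subsets of $S$ where $Q$ is smooth, $\mu$ has the density
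\[
\varrho=\frac{\Delta Q}{4\pi},\qquad\Delta=4\partial\db .
\]
For bounded $U$ with smooth boundary, the balayage $\nu=\mathrm{Bal}(\mu|_U,\partial U)$ is the measure on $\partial U$ whose logarithmic potential agrees with that of $\mu|_U$ outside $U$.

\section{Main results}

\begin{assumption}\label{assQ}
$Q$ is admissible, and continuous in a neighborhood of $S$.
\end{assumption}
\begin{assumption}\label{assU}
$U$ is a finite union of bounded $C^\infty$ Jordan domains with disjoint closures, $\overline U$ lies in the interior of $S$, and $Q$ is $C^\infty$ with $\Delta Q>0$ near $\overline U$.
\end{assumption}
Nothing is assumed about $\partial S$. Under these assumptions $\nu$ has a smooth positive density $\nu'=d\nu/|dz|$.

\begin{theorem}\label{main}
Fix $\beta\in(0,2)$. There are real numbers $p_\beta$ and $\kappa_\beta$, depending only on $\beta$, with the following properties.

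\smallskip\noindent(i) If Assumptions \ref{assQ} and \ref{assU} hold, then for some $\delta=\delta(\beta,Q,U)>0$,
\begin{align}\label{expansion}
\log\mathcal P_n=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+O(n^{\frac12-\delta}),\qquad n\to\infty,
\end{align}
where
\begin{align*}
C_1&=-\frac\beta4\Big(\int_{\partial U}Q\,d\nu-\int_UQ\,d\mu\Big),\qquad C_2=-\Big(1-\frac\beta4\Big)\mu(U),\\
C_3&=p_\beta\,\mu(U)+\Big(1-\frac\beta4\Big)\Big(\int_U\log\varrho\,d\mu-2\int_{\partial U}\log\nu'\,d\nu\Big),\qquad
C_4=\kappa_\beta\int_{\partial U}\sqrt{\varrho}\,|dz| .
\end{align*}
(ii) Consider the spherical ensemble, in which $e^{-n\frac\beta2Q}$ is replaced by $(1+|z|^2)^{-\frac\beta2(n-1)-2}$, and let $U$ be any finite union of bounded $C^\infty$ Jordan domains with disjoint closures. Then \eqref{expansion} holds with $Q=\log(1+|z|^2)$, $d\mu=\varrho\,d^2z$, and $n$ replaced by $n-1+\frac4\beta$ on the right-hand side.
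\end{theorem}

\begin{remark}\label{rem:kappa}
The constant $\kappa_\beta$ is a second moment of the density profile near a wall. For $\Lambda\ge1$, consider $\lceil\Lambda L^3\rceil$ points confined to $|z|\le L$, with the weight $\exp(-\frac{\pi\beta}2|z|^2-\Lambda(\im z)_-^2)$ in place of $e^{-n\frac\beta2Q}$. Let $R_\Lambda(t)$ be the limit as $L\to\infty$ of their density at the point $it$. Then
\begin{align}\label{kappa}
\kappa_\beta=-2\pi\beta J,\qquad J=\lim_{\Lambda\to\infty}J(\Lambda),\qquad J(\Lambda)=\int_0^\infty t^2\big(R_\Lambda(t)-1\big)dt .
\end{align}
The existence of these limits is part of the proof.
\end{remark}

\begin{remark}
Theorem \ref{main} does not settle all of \eqref{conj}. We do not reach the terms $C_5\log n+C_6$, we do not treat $\beta\ge2$, and we have no closed form for $p_\beta$ or $\kappa_\beta$. The leading order result of \cite{C2023} also allows rougher, multiply connected and unbounded holes.
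\end{remark}

\subsection{An example: the elliptic Ginibre point process}
For an ellipse $z=a\cos\theta+ic\sin\theta$ and constant $\varrho$, the measure $\nu$ is proportional to $(a^2\sin^2\theta+c^2\cos^2\theta)d\theta$, see \cite{AR,C2023}. Substituting this in Theorem \ref{main} gives the following.

\begin{corollary}
Let $\beta\in(0,2)$, $\tau\in[0,1)$ and $Q(z)=(|z|^2-\tau\re z^2)/(1-\tau^2)$. Let $U$ be an ellipse with semi-axes $a,c$, whose closure lies in the interior of $S$. With $N=nac/(1-\tau^2)$,
\begin{align*}
\log\mathcal P_n={}&-\frac\beta4\frac{ac}{a^2+c^2}N^2-\Big(1-\frac\beta4\Big)N\Big(\log\frac{Nac(a+c)^2}{4\pi(a^2+c^2)^2}+\frac{(a-c)^2}{a^2+c^2}\Big)\\
&+p_\beta N+\kappa_\beta\frac{|\partial U|}{\sqrt{\pi ac}}\sqrt N+O(N^{\frac12-\delta}).
\end{align*}
\end{corollary}

\subsubsection*{Related works and discussion}
Without a hole, the free energy is known up to $o(n)$ for all $\beta$ \cite{LS17}, and to all orders for $\beta=2$ and regular connected droplets \cite{BHWY}. For gases living on a Jordan curve, see \cite{JW}.

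Several of our tools come from elsewhere. Boursier and Lebl\'e \cite{BL} proved exponential decay of bulk correlations for $\beta\le2$ by conjugating a Helffer--Sj\"ostrand equation \cite{HS} with an exponential weight. The complex Hessian of the Coulomb energy is also exploited in \cite{Ros}. Lemmas \ref{HS} and \ref{Agmon} are a version of this method for general weights, and we prove them in the form we need. The bound in Lemma \ref{Agmon} (d) also belongs to the theory of Lorentzian polynomials \cite{ALOV,BH,Zhang}. Density bounds from mean value inequalities appear in \cite{Thoma}, and the proof of Lemma \ref{fluct} is close to \cite{CH}. Section \ref{sec:def} uses the transport method of \cite{BBNY,LS18}, with a map that preserves the equilibrium measure on a curve as in \cite{JW}.

The difficulty specific to holes is the presence of two scales. The displaced points sit at distance of order $1/n$ from $\partial U$, while $C_4$ is produced at distance $n^{-1/2}$. At intermediate distances $y$ the density is of order $y^{-2}$, and we only get decay of correlations as a power of $y$. The classical Hardy inequality, with its constant $\frac14$, bounds the interaction of the two scales by roughly $\sqrt n$, which is just not enough. Our main new estimate, Lemma \ref{hardy}, shows that the gas strictly improves this constant. A second difficulty is that there is no solvable hole to compare with. We replace such a comparison by a functional equation coming from the covering $z\mapsto z^k$.

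\subsubsection*{Outline of the rest of the paper}
\begin{itemize}
\item Section \ref{sec:gen} contains covariance and density estimates for general weights.
\item Section \ref{sec:loc} shows that $\mathcal P_n$ essentially depends only on $Q$ near $\overline U$, and treats the bulk.
\item Section \ref{sec:wall} analyzes the layer near $\partial U$.
\item Section \ref{sec:def} deforms $U$ into a disk. This proves Theorem \ref{main} up to an unknown function of $n\mu(U)$.
\item Section \ref{sec:cov} shows that this function is linear up to the error in \eqref{expansion}.
\end{itemize}

\section{Coulomb gases with general weights}\label{sec:gen}

From now on $b=\beta/2\in(0,1)$. We write $D(x,r)$ for an open disk, $\D=D(0,1)$, and $c,C$ for positive constants. We fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Let $w\ge0$ satisfy $0<\int(1+|z|)^{2b(n-1)}w\,d^2z<\infty$. The \emph{gas} $(w,n)$ has the density
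\[
p=\frac1{n!\,Z_n(w)}\prod_{j<k}|z_j-z_k|^{2b}\prod_jw(z_j).
\]
Put $w_x(z)=|z-x|^{2b}w(z)$. A superscript $x$ refers to the gas $(w_x,n-1)$. The one- and two-point functions are $\rho(x)=w(x)Z_{n-1}(w_x)/Z_n(w)$ and $\rho_2(x,z)=\rho(x)\rho^x(z)$. The function $\rho/w$ is an average of functions $|q|^{2b}$ with $q$ a polynomial, so its logarithm is subharmonic. Where $w$ is locally bounded, differentiation gives
\begin{align}\label{v}
\mathsf v(x):=\Delta\log\frac\rho w(x)=4b^2\Var^x\sum_j\frac1{x-z_j}.
\end{align}

\subsection{The Helffer--Sj\"ostrand equation}
Call $w=e^{-V}$ \emph{regular} if $V-(b(n-1)+2)\log(1+|z|^2)$ is smooth on the Riemann sphere $\hat\C$. In this subsection $w$ is regular. Fix any smooth metric $g|dz|^2$ on $\hat\C$, write $g_j=g(z_j)$, and set
\[
\langle F,G\rangle=n\E[F\overline G],\qquad\delta_jY=-\frac{\partial_j(pY)}p,\qquad
\cQ(Y)=\|\delta_1Y\|^2+\sum_{j\ge2}\Big\|\sqrt{g_1/g_j}\;\db_jY\Big\|^2 .
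\]
Thus $\delta_j$ is the formal adjoint of $\db_j$. Here $Y$ is the coefficient of a vector field $Y\partial/\partial z_1$ on $\hat\C^n$, symmetric in $z_2,\dots,z_n$. A \emph{test field} is a smooth such field vanishing near the diagonals $\{z_i=z_j\}$. Let $\mathcal D$ be the closure of the test fields for the norm $(\cQ(Y)+\|\sqrt{g_1}Y\|^2)^{1/2}$.

\begin{lemma}\label{HS}
For each symmetric $F\in L^2(p)$ there is $X\in\mathcal D$ such that, for all $Y\in\mathcal D$ and all symmetric $G\in L^2(p)$,
\begin{align}\label{HSeq}
\cQ(X,Y)=\langle F,\delta_1Y\rangle,\qquad\Cov(F,G)=\langle\delta_1X,G\rangle .
\end{align}
\end{lemma}
\begin{proof}
Constants in this proof may depend on $n,w,g$. We construct $X$ with norm at most $C\|F\|$, so we may assume that $F$ is smooth.

\emph{Step 1: existence.} Let $d$ be the chordal distance. The function $-\sum_{i<j}\log d(z_i,z_j)$ is a strictly plurisubharmonic exhaustion of the complement of the diagonals. On its smooth sublevel sets, with the product metric and the measure $p$, we use three classical facts \cite{Hor,FK}.
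\begin{itemize}
\item If $-i\partial\db\log p$ is at least $c$ times the K\"ahler form, every $\db$-closed $(0,1)$-form $u\in L^2$ is $\db$ of a function of norm at most $C\|u\|$, where $C$ depends only on $c$.
\item When $\db$ is solvable in this way, there is a unique $\db$-closed $u$ in the domain of $\db^*$ such that $F-\db^*u$ is holomorphic. It is smooth up to the boundary, and $\|u\|\le C\|\db^*u\|\le C\|F\|$.
\item By the Morrey--Kohn--H\"ormander identity, $\|\bar\nabla u\|^2\le\|\db^*u\|^2+C\|u\|^2$, where $C$ depends only on a lower bound for $-i\partial\db\log p$.
\end{itemize}
Off the diagonals, $-\partial_i\db_j\log p$ is the diagonal matrix with entries $\partial\db V(z_j)$. It is positive for $V=(b(n-1)+2)\log(1+|z|^2)$, and all regular weights give equivalent norms. So the conclusions hold for $w$, uniformly in the sublevel set. Take a weak limit and write $u=\sum g_jX_jd\bar z_j$. The family $(X_j)$ is equivariant under permutations, it is square integrable together with its $\db$-derivatives, and off the diagonals
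\begin{align}\label{system}
\sum_j\delta_jX_j=F-h,\qquad g_j\db_iX_j=g_i\db_jX_i\quad(i\neq j),
\end{align}
with $h\in L^2(p)$ holomorphic and symmetric. Since $b<1$, the function $h\prod_{i<j}(z_i-z_j)$ is locally in unweighted $L^2$, so it extends holomorphically. It is antisymmetric, so $h$ also extends. Hence $h$ is constant.

\emph{Step 2: behavior at a diagonal.} We work near a point where $t=z_1-z_2$ vanishes and no other coordinates coincide. The functions $tX_j$ and their $\db$-derivatives are in $L^2(|t|^{2b-2})\subset L^2$, and $\{t=0\}$ is removable for $\db$ in $L^2$. Since $|t|^{2b-2}$ is an $A_2$ weight, the Beurling transform is bounded on $L^2(|t|^{2b-2})$. Thus $\nabla(tX_j)\in L^2_{\rm loc}(|t|^{2b-2})$. Now
\[
\sum_j\delta_jX_j=-\frac1t\sum_j\partial_j(tX_j)+(1-b)\frac{X_1-X_2}t+O\Big(\sum_j|X_j|\Big),
\]
so $(X_1-X_2)/t\in L^2_{\rm loc}(|t|^{2b})$. The functions $t(X_1+X_2)$ and $tX_j$, $j\ge3$, are odd in $t$. The Poincar\'e inequality on the circles $|t|=\text{const}$ then shows that $(X_1+X_2)/t$ and $X_j/t$ are in $L^2_{\rm loc}(|t|^{2b})$. Hence $X_j/t$ and $\nabla X_j$ lie in this space for every $j$.

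\emph{Step 3: conclusion.} Let $X=X_1$. By Step 2, on almost every coordinate line we may integrate by parts with no contribution from the punctures. The identity \eqref{bochner} below then bounds the $(1,0)$-part of the covariant derivative of $X$, for the Chern connection of the weighted norm, by $X$ and its $\db$-derivatives. So $X$ has finite energy on $\hat\C^n$. Truncating its pointwise norm and using logarithmic cutoffs near the diagonals, which have zero capacity, we get $X\in\mathcal D$. In particular $\E\,\delta_1X=0$, so $h=\E F$, and the second identity in \eqref{HSeq} follows by symmetry. Finally, $\db_1$ commutes with $\delta_j$ off the diagonals for $j\ne1$. Applying $\db_1$ to \eqref{system} gives
$\db_1\delta_1X+\sum_{j\ge2}\delta_j(g_1g_j^{-1}\db_jX)=\db_1F$, which is the first identity.
\end{proof}

For a symmetric $F$, let $F'$ denote $F$ minus any bounded function of $z_2,\dots,z_n$. For $F=\sum f(z_j)$ we take $F'=f(z_1)$, so that $\|F'\|^2=\int|f|^2\rho$. Functions of one variable inside $\|\cdot\|$ are evaluated at $z_1$.

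\begin{lemma}\label{Agmon}
(a) Let $\check V$ be continuous, with $w\le e^{-\check V}$, and let $\Delta\check V$ be a measure that is nonnegative near $\infty$. For a test field $Y$, regard $\psi=|Y|\,(np\,w(z_1)e^{\check V(z_1)})^{1/2}$ as a function of $z_1$ with values in $L^2(\C^{n-1})$. Then
\[
4\|\delta_1Y\|^2\ge\int_\C|\nabla\psi|^2+\frac12\int_\C|\psi|^2\Delta\check V .
\]
(b) Let $\phi$ be real and Lipschitz on $\hat\C$. Suppose that $\||\nabla\phi|Y\|^2\le4\theta\cQ(Y)$ for all test fields, with $\theta<1$. Then $X$ from Lemma \ref{HS} satisfies
\[
\cQ(e^\phi X)^{1/2}\le\frac2{1-\theta}\|e^\phi F'\|,\qquad|\Cov(F,G)|\le\frac4{1-\theta}\|e^\phi F'\|\,\|e^{-\phi}G'\| .
\]
(c) If $\|\sqrt gY\|^2\le C\|\delta_1Y\|^2$ for all test fields, then $\Var F\le C\,\E\sum_j|\db_jF|^2/g_j$ for smooth symmetric $F$.

\noindent(d) For bounded $f$, $\Var\sum f(z_j)\le\int|f|^2\rho$.
\end{lemma}
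\begin{proof}
(a) By a logarithmic cutoff we may assume that $Y=0$ near $z_1=\infty$. Freeze $z_2,\dots,z_n$. The integral $\int|\partial(pY)|^2/p$ decreases if we keep $pY$ fixed and replace $w(z_1)$ by $e^{-\check V(z_1)}$ in the denominator. This does not change $\psi$. So we may assume $w=e^{-\check V}$, and by mollification that $\check V$ is smooth. Integration by parts gives
\begin{align}\label{bochner}
\int|\delta Y|^2p=\int\big(|\db Y|^2-|Y|^2\,\partial\db\log p\big)p .
\end{align}
Combine this with $|\nabla(|Y|\sqrt p)|^2\le2(|\delta Y|^2+|\db Y|^2)p$.

(b) Let $W=e^\phi X$ and take $Y=e^\phi W$ in \eqref{HSeq}. We have $\re\cQ(X,Y)=\cQ(W)-\frac14\||\nabla\phi|W\|^2\ge(1-\theta)\cQ(W)$. Also $\delta_1(e^{\pm\phi}W)=e^{\pm\phi}(\delta_1W\mp W\partial\phi)$, and the bracket has norm at most $2\cQ(W)^{1/2}$. The range of $\delta_1$ is orthogonal to functions of $z_2,\dots,z_n$, so $F,G$ may be replaced by $F',G'$ on the right-hand sides of \eqref{HSeq}. Both bounds follow.

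(c), (d) By \eqref{HSeq}, $\Var F=\cQ(X)=\langle X,\db_1F\rangle=\langle\delta_1X,F'\rangle$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Estimates valid for all weights}
By approximation, Lemma \ref{Agmon} (d) holds for every weight. Let $\#A$ be the number of points in $A$. Applying (d) to the weights $we^{t\one_A}$ gives
\begin{align}\label{poisson}
\E\,e^{\#A}\le e^{2\rho(A)} .
\end{align}
Let $\mathsf g(x,z)=|x-z|^{2b}Z_n(w)Z_{n-2}((w_x)_z)/(Z_{n-1}(w_x)Z_{n-1}(w_z))$, so that $\rho_2=\mathsf g\,\rho\otimes\rho$. For regular $w$, (d) says that the continuous kernel $1-\mathsf g$ is positive semi-definite. It equals $1$ on the diagonal, so $\sqrt{2\mathsf g}$ is the distance between unit vectors in a Hilbert space. With Ptolemy's inequality this gives, for $\mathsf g_{ij}=\mathsf g(x_i,x_j)$,
\begin{align}\label{ptolemy}
\mathsf g\le2,\qquad\mathsf g_{12}\mathsf g_{34}\le2(\mathsf g_{13}\mathsf g_{24}+\mathsf g_{14}\mathsf g_{23}).
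\end{align}
By approximation, \eqref{ptolemy} holds at all points of $\C$ and for every weight, even if an atom is added to it.

\begin{lemma}\label{upper}
If $\log w+|z|^2/(4r^2)$ is subharmonic in $D(x,r)$, then $\rho\le Cr^{-2}$ in $D(x,r/2)$.
\end{lemma}
\begin{proof}
Take $D(x,r)=\D$. The functions $\rho$ and $\rho^z/|\cdot-z|^{2b}$ are subharmonic up to bounded factors, and $\rho^z\le2\rho$. Let $s=(1-|z|)/4$ and $B=D(z,\epsilon s)$. The sub-mean value inequality gives
\[
\rho(B)^2\le\rho(B)+\iint_{B^2}\rho_2\le\rho(B)\Big(1+C\epsilon^{2+2b}s^2\sup_{D(z,2s)}\rho\Big),\qquad\rho(z)\le\frac{C\rho(B)}{(\epsilon s)^2}.
\]
So $A=\sup(1-|z|)^2\rho(z)$ satisfies $A\le C\epsilon^{-2}+C\epsilon^{2b}A$. After shrinking the disk slightly, $A$ is finite. Choose $\epsilon$ small.
\end{proof}

\begin{lemma}\label{field}
Let $S_a=\sum_j(z_j-x)^{-a}$, and let $a,a'\ge1$ be integers. Suppose that in $D(x,r)$ either $w=0$, or $w=|z-x|^\gamma e^{-V}$ with $V$ continuous, $\Delta V\le r^{-2}$ and $a+a'<\gamma+2$. Then
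\[
\E\big[|S_a-\E S_a|\,|S_{a'}-\E S_{a'}|\big]\le Cr^{-a-a'},
\]
where $C$ depends only on $b,a,a',\gamma$.
\end{lemma}
\begin{proof}
\emph{Case 1: $w=0$ in $D(x,r)=\D$.} Here $w$ may have an atom outside $\D$. Consider the random harmonic function $H(z)=2b\sum\log|1-z/z_j|$ on $\D$, and the even convex functional $\mathsf D(\xi)=\log\E e^\xi+\log\E e^{-\xi}$. For $z\in\D$ and a unit vector $e$, let $\xi_{z,e}=\epsilon(1-|z|)\partial_eH(z)$. Then $A=\sup\mathsf D(\xi_{z,e})$ is finite.

Let $3t=\epsilon(1-|z|)$, let $x_1,\dots,x_4$ be $z+3te$, $z+te$, $z-te$, $z-3te$, and put $\xi_i=H(x_1)+H(x_i)-\frac12\sum_lH(x_l)$. The second inequality in \eqref{ptolemy}, for $n+2$ points and the weight $w\prod_l|\cdot-x_l|^{-b}$, gives
\[
\mathsf D(\xi_2)\le C+\max\{\mathsf D(\xi_3),\mathsf D(\xi_4)\}.
\]
By the formulas of Taylor and Poisson, $\xi_2,\xi_3,\xi_4$ equal $\frac43\xi_{z,e},\frac23\xi_{z,e},0$, up to integrals of the variables $\xi_{z',e}$ against measures of total variation $O(\epsilon)$. Convexity now yields $A\le C+(\frac12+C\epsilon)A$. So $A\le C$ for a small fixed $\epsilon$, and $\Var S_1\le C$. The same bound holds at nearby centers, and Cauchy's formula gives $\Var S_a\le C$.

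\emph{Case 2.} Take $D(x,r)=D(0,4)$. Let $\eta$ be the configuration in $\D$, and let $T$ be the part of $S_a$ coming from the other points. By Case 1, $\Var(T|\eta)\le C$. We claim that adding a point $z$ to $\eta$ changes $\E[T|\eta]$ by at most $C$. Indeed, the equal mixture of the two conditional laws is a gas whose weight in $\D$ is a single atom at $z$. One of the circles $|\zeta|=\frac13,\frac23$ is at distance at least $\frac16$ from $z$. Up to $O(1)$, $T$ is the integral of $\frac1{2\pi i}\zeta^{-a}\sum(z_j-\zeta)^{-1}$ over that circle. So $T$ has bounded variance under the mixture by Case 1, which proves the claim. Hence, with $s_a=\E[T|\eta=\emptyset]$,
\[
\E\big[|S_a-s_a|^2\,\big|\,\eta\big]^{1/2}\le C\Big(1+\sum_{z\in\eta}|z|^{-a}\Big).
\]
Lemma \ref{upper} and the sub-mean value inequality give $\rho\le C|z|^\gamma$ in $\D$, and $\rho_2\le2\rho\otimes\rho$. The result follows.
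\end{proof}

\section{Locality and spherical models}\label{sec:loc}

\subsection{Locality}
Let $N$ be a large parameter. A quantity is \emph{tame} if it is $O(N^K)$ for some fixed $K$, and \emph{negligible} if it is $O(N^{-K})$ for every $K$. Let $A$ be a closed smooth Jordan domain, $A_r$ its $r$-neighborhood, and fix $\epsilon>0$. We say that $(w,n)$ is \emph{screened} on the collar $A_r\setminus A$ if there is a continuous subharmonic $\check V$ on $\C$ such that
\[
w\le e^{-\check V},\quad\check V\le2bn\log^+|z|+O(1)\quad\text{on }\C,\qquad
w\ge e^{-\check V-1},\quad\Delta\check V\ge N^\epsilon r^{-2}\quad\text{on }A_r\setminus A .
\]
We also require $n$, $r^{\pm1}$, $\log Z_n(w)$ and $\log Z_n(w\one_{A_r\setminus A})$ to be tame. This is evident in all the applications below.

\begin{lemma}\label{local}
Let $(w_0,n_0)$ and $(w_1,n_1)$ be screened on $A_r\setminus A$. Suppose that $w_1=w_0e^{\re H}$ on $A_r$, with $H$ holomorphic and tame. Then the laws of the two configurations in $A$ are at negligible total variation distance.
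\end{lemma}
\begin{proof}
Let $F$ be a real function of the points in $A$, with $|F|\le1$. Subtracting its value on $\{z_2,\dots,z_n\}$, we get an $F'$ that vanishes unless $z_1\in A$. Consider any screened gas. We may approximate its weight by regular weights that obey the same bounds, with $e^{-\check V-2}$ in place of $e^{-\check V-1}$. By Lemma \ref{Agmon} (a), $\cQ(Y)\ge cN^\epsilon r^{-2}\|\one_{A_r\setminus A}Y\|^2$. So Lemma \ref{Agmon} (b) applies with $\phi=-cN^{\epsilon/2}\min\{\dist(z,A)/r,\frac12\}$. It shows that
\begin{align}\label{decay}
\Cov\Big(F,\sum f(z_j)\Big)\text{ is negligible if $f$ is tame and vanishes on }A_{r/2}.
\end{align}
If $\chi_1$ is a cutoff equal to $1$ on $A_{r/2}$ and supported in $A_r$, then $\Cov(F,\sum(\chi_1H)(z_j))=\langle X,H\db\chi_1\rangle$ is negligible as well. We now connect the two gases in three steps, each of which changes $\E F$ negligibly.

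First multiply $w=w_i$ by $t\in(0,1]$ outside $A_r$. By \eqref{decay}, $t\partial_t\E F$ is negligible. For $t\le e^{-N}Z_n(w\one_{A_r})/Z_n(w)$ the law is within $e^{-N}$ of that for $t=0$. So we may assume that both weights vanish outside $A_r$.

Next, consider $n+1$ points with the weight $w+tR^{-2bn-2}\one_{R<|z|<2R}$, which is at most $e^{-\check V}$ for large $R$. For a suitable fixed $t$, as $R\to\infty$ the annulus contains no point or one point, each with probability tending to $\frac12$. In these two cases the rest of the configuration tends to $(w,n+1)$ and $(w,n)$ respectively. By \eqref{decay}, with $f$ the indicator of the annulus, these gases give the same $\E F$ up to a negligible error. Repeating this, we may assume $n_0=n_1$.

Finally, the gases with weights $w_0e^{t\re H}$ are screened by $(1-t)\check V_0+t\check V_1$. Splitting $H=\chi_1H+(1-\chi_1)H$ shows that $\partial_t\E F$ is negligible.
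\end{proof}

We record three consequences.
\begin{itemize}
\item[(L1)] For $U\subset A$, the two values of $\log\mathbb P(\#U=0)$ differ negligibly. Indeed, this quantity is $-\int_0^1\E_t\#U\,\frac{dt}t$, where $\E_t$ refers to the weight multiplied by $t$ in $U$. The range $t\le e^{-N^K}$ contributes negligibly for large $K$.
\item[(L2)] Similarly, let $f$ be tame and supported in $A$, and let all $(w_ie^{-tf},n_i)$, $t\in[0,1]$, be screened. Then the two values of $\log(Z_{n_i}(w_ie^{-f})/Z_{n_i}(w_i))$ differ negligibly.
\item[(L3)] Inside disks where $\Delta\log w$ and the inverse radius are tame, Lemma \ref{local} and \eqref{decay} give pointwise estimates for $\rho$ and $\rho_2$, because these functions have tame H\"older norms there. To see this, use Lemma \ref{upper} and the fact that, for holomorphic $q$, a H\"older norm of $|q|^{2b}$ on a disk is controlled by its integral over a larger disk.
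\end{itemize}

\subsection{Spherical models}
A \emph{spherical model} $(U,V,n)$ consists of a bounded smooth Jordan domain $U$, or $U=\emptyset$, and a regular weight $e^{-V}$ such that $m\,d^2z$ is a positive area form on $\hat\C$, where $m=\Delta V/(4\pi b)$. The total mass of $m$ is $n-1+2/b$. The gas of the model is $(e^{-V}\one_\Omega,n)$, where $\Omega=\C\setminus U$. All estimates are uniform when $(U,m/n)$ ranges over a compact set of such data in the $C^\infty$ topology.

Put $\Gamma=\partial U$ and $y=\dist(z,U)$. Let $\tau$ solve $\Delta\tau=-\Delta V/n$ in $U$ with $\tau=0$ on $\Gamma$, and define
\[
M=\frac{\Delta(V+n\tau\one_U)}{4\pi b}=m\one_\Omega\,d^2z+\lambda\,|dz|_\Gamma,\qquad\lambda=\frac{n|\nabla\tau|}{4\pi b}\asymp n,\qquad\xi=\sum_j\delta_{z_j}-M .
\]
Thus $\lambda|dz|$ is the balayage of $m\one_U$.

Consider a collar of width at least $n^{-1/2+\epsilon}$ in a fixed bounded set. Any weight that is at most $e^{-V}$, with equality on the collar, is screened there when the number of points is tame and at least $n$. One takes for $\check V$ the function $V$ minus a fixed smooth nonnegative function that vanishes on a large disk and equals $2\log(1+|z|^2)$ near $\infty$.

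Local data can always be completed to a spherical model:
\begin{itemize}
\item[(E)] Let $V_0$ be smooth with $\Delta V_0>0$ near a closed smooth Jordan domain $A$. If $n\asymp N$ and $n\ge CN$, then $NV_0$ agrees near $A$ with the potential of a spherical model with $n$ points, which equals $(b(n-1)+2)\log(1+|z|^2)+\text{const}$ near $\infty$.
\end{itemize}
To prove (E), take a convex function of the exterior Green function of $A$ and form its regularized maximum with $\log(1+|z|^2)-C$. This produces a smooth subharmonic $\Theta$ that vanishes near $A$, is strictly subharmonic outside a prescribed neighborhood of $A$, and equals $\log(1+|z|^2)-C$ near $\infty$. Cut off $V_0$ and use $NV_0+(b(n-1)+2)\Theta$.

We also need a standard polynomial estimate.
\begin{itemize}
\item[(B)] Let $E$ be a closed set whose components have diameter at least $c$, and let $q$ be a polynomial of degree $O(n)$. Suppose that $|q|^{2b}e^{-V}$ attains its maximum over $E$ at $z_0$, and that $V$ is $O(n)$-Lipschitz on $D(z_0,c)$. Then $|q|^{2b}e^{-V}$ exceeds a fixed fraction of this maximum on $D(z_0,cn^{-3})$.
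\end{itemize}
Indeed, $|q|\le C|q(z_0)|$ on a continuum through $z_0$ of diameter comparable to $1/n$. Its Green function is $O(1/n)$ on $D(z_0,n^{-3})$, so the Bernstein--Walsh and Cauchy inequalities apply.

\begin{lemma}\label{fluct}
In a spherical model, $\E|\int\varphi\,d\xi|^2\le C(\log n)^2\|\varphi\|^2_{C^2(\hat\C)}$.
\end{lemma}
\begin{proof}
Subtract from $M$ a fixed smooth measure of mass $2/b$ supported away from $\overline U$. This gives $M'\ge M/2$ of mass $n-1$. Let $\Phi_j=2b\int\log d(\cdot,z)\,d(\sum_{i\ne j}\delta_{z_i}-M')(z)$. Given the other points, $z_j$ has a density proportional to $e^{\Phi_j+O(1)}$ with respect to spherical area on $\Omega$. Since $\Phi_j$ is harmonic in $U$, its maximum is attained outside $U$. By (B), after a rotation of the sphere, with probability at least $1-n^{-2}$ we have $\Phi_j(z_j)\ge\max\Phi_j-C\log n$ for all $j$. On the other hand,
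\[
\sum_j\Big(\Phi_j(z_j)-\frac1{n-1}\int\Phi_j\,dM'\Big)=2b\iint_{z\ne z'}\log d(z,z')\;d\Big(\sum_j\delta_{z_j}-M'\Big)^{\otimes2}+O(n)\le Cn\log n,
\]
by smearing each point over a circle of radius $n^{-2}$ and using positivity of the logarithmic energy. So for some $j$ we have $\int(\max\Phi_j-\Phi_j)dM'\le Cn\log n$. The measure $M'/n$ dominates a multiple of area on $\Omega$ and of length on $\Gamma$, and $\Phi_j$ is harmonic in $U$. Hence $\|\max\Phi_j-\Phi_j\|_{L^1(\hat\C)}\le C\log n$. Integrate against $\Delta\varphi$.
\end{proof}

From now on $\epsilon>0$ is small, and the constant in an exponent $C\epsilon$ does not depend on $\epsilon$. Let $\rho_2^T=\rho_2-\rho\otimes\rho$.

\begin{lemma}\label{bulk}
Consider points of a spherical model in a fixed bounded set, with $y\ge n^{-1/2+2\epsilon}$. There are numbers $a_0=1+O(n^{-1+C\epsilon})$ and $a_1,a_2=O(n^{C\epsilon})$, depending only on $n,\epsilon,b$, such that
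\begin{align}\label{bulkrho}
\rho=a_0m+a_1\frac{\Delta m}m+a_2\frac{|\nabla m|^2}{m^2}+O(n^{-1+C\epsilon}).
\end{align}
Moreover, $\rho_2^T(x+\frac u2,x-\frac u2)$ is negligible for $|u|\ge n^{-1/2+\epsilon/2}$. For smaller $u$ it is a function of $(x,|u|)$ of size $O(n^2)$, plus $O(n^{1+C\epsilon})$.
\end{lemma}
\begin{proof}
The decay follows from \eqref{decay} and (L3). Put $\zeta=\sqrt{m(x)}(z-x)$ and $L=n^\epsilon$. For $|\zeta|\le L$, Taylor's formula gives
\[
V=\re H+\pi b|\zeta|^2+f,\qquad f=q_3+q_4+q_5+O(n^{-2}L^6),
\]
with $H$ a polynomial and $q_k=O(n^{1-k/2}L^k)$ homogeneous of degree $k$ and divisible by $|\zeta|^2$. Let $w_*=e^{-\pi b|\zeta|^2}\one_{|\zeta|\le2L}$. The gas $(w_*e^{-f\one_{|\zeta|\le L}},n)$ is screened on $L/2<|\zeta|\le L$: continue $\pi b|\zeta|^2-\frac12$ logarithmically beyond $|\zeta|=2L$. By Lemma \ref{local} and (L3), we may compute $\rho$ and $\rho_2$ in this gas.

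Its correlation functions are those of $(w_*,n)$, multiplied by $e^{-f}$ at their arguments and by ratios of expectations of $\exp(-\sum_{|\zeta_j|\le L}f(\zeta_j))$. By \eqref{poisson}, \eqref{ptolemy} and Lemma \ref{upper}, we can expand in powers of $n^{-1/2}$, with coefficients $O(L^C)$ and remainder $O(n^{-2}L^C)$. Both $\rho(0)$ and $\rho_2^T(\zeta,-\zeta)$ are unchanged when $f(\zeta)$ is replaced by $f(-\zeta)$, so the odd orders vanish. Since $w_*$ is radial, this proves the claim on $\rho_2^T$. The second order term of $\rho(0)$ is a linear function of $q_4$ plus a quadratic function of $q_3$, both rotation-invariant. This gives the form \eqref{bulkrho}. The estimate for $a_0$ then follows from Lemma \ref{fluct}.
\end{proof}

\section{The layer near the wall}\label{sec:wall}

In this section $(U,V,n)$ is a spherical model with $U\ne\emptyset$.

\begin{proposition}\label{layer}
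The limits in Remark \ref{rem:kappa} exist. Let $f$ be real, with $f/n$ bounded in $C^3(\Omega)$ and $f=|\nabla f|=0$ on $\Gamma$, and put $f_1=\chi(n^{1/2-2\epsilon}y)f\one_\Omega$. If $\epsilon$ is small enough, then for some $\delta>0$,
\[
\int_\Omega f_1(\rho-m)\,d^2z=\frac J2\int_\Gamma\frac{\Delta f}{\sqrt m}\,|dz|+O(n^{\frac12-\delta}).
\]
\end{proposition}

\subsection{Softening the wall}
Let $\vartheta(s)=s^2/2$ on $[0,1]$ and $\vartheta(s)=s-\frac12$ for $s\ge1$. Define
\[
V_\ell=V+n\ell\,\vartheta(\tau/\ell)\one_U,\qquad\omega=\one_\Omega+t\one_U,\qquad w_{\ell,t}=\omega e^{-V_\ell}.
\]
We first fix $\ell=1/n$ and let $t$ go from $0$, which is the hard wall, to $1$. We then fix $t=1$ and increase $\ell$ to a value $\ell_*\asymp n^{-1/10}$. Let $\Sigma=\{z\in\overline U:\tau\le\ell\}$ and $\sigma=\sqrt{n/\ell}$, so that $\sigma\ell\ge1$. The function $V_\ell$ is subharmonic, it is harmonic in $U\setminus\Sigma$, and $\Delta V_\ell\asymp\sigma^2$ in $\Sigma$.

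Define the local length scale $r(z)$ by
\[
r^{-2}=(\sigma^{-1}+\dist(z,\Sigma))^{-2}\ \text{ in }U,\qquad r^{-2}=m+(\sigma^{-1}+y)^{-2}\one_{y\le1}\ \text{ in }\Omega .
\]
Then $\Delta V_\ell\le Cr^{-2}$. The one-dimensional trace and Hardy inequalities along the normals to $\Gamma$, together with the Poincar\'e inequality deep inside $U$, give
\begin{align}\label{weakhardy}
\sigma\int_\Gamma|\psi|^2\le C\int_\Sigma\big(|\nabla\psi|^2+|\psi|^2\Delta V_\ell\big),\qquad
\int_\C\frac{|\psi|^2}{r^2}\le C\int_\C\big(|\nabla\psi|^2+|\psi|^2\Delta V_\ell\big).
\end{align}
The next three lemmas concern the gases $(w_{\ell,t},n)$ with $t>0$, and are uniform along the path. Whenever Lemma \ref{Agmon} is used, $\vartheta$ and $\omega$ are first replaced by arbitrarily close smooth approximations that leave the weight unchanged on $\Omega$. The metric is chosen with $g\asymp\omega r^{-2}$.

\begin{lemma}\label{palm}
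For $x$ in a bounded set and smooth symmetric $F$, we have $\Var^xF\le C\,\E^x\sum_j|\db_jF|^2/g_j$.
\end{lemma}
\begin{proof}
Let $r_0=r(x)$ and, for a small fixed $a>0$,
\[
\Psi(z)=\frac1{2a}\log\big((|z-x|^2+r_0^2)^a+r_0^{2a}/a\big).
\]
Then $0\le\Psi-\frac12\log(|z-x|^2+r_0^2)\le C_a$, and $\Delta\Psi\le3a/(|z-x|^2+r_0^2)\le Ca\,r^{-2}$ on a large fixed disk. Outside that disk we cut off the bounded difference; the resulting Laplacian is $O(m/n)$ there. Apply Lemma \ref{Agmon} (a) to the weight $(|z-x|^2+\eta)^bw_{\ell,t}$, where $\eta\downarrow0$, with $\check V=V_\ell-2b\Psi$. For small $a$, \eqref{weakhardy} gives
\[
\|\delta_1Y\|^2\ge c\int\big(|\nabla\psi|^2+r^{-2}|\psi|^2\big)\ge c\int r^{-2}|\psi|^2\max\Big\{1,\frac{r_0}{|z-x|}\Big\}^{2b}\ge c\|\sqrt gY\|^2 .
\]
The second step is the Sobolev inequality on $D(x,cr_0)$, and uses $b<1$. Now apply Lemma \ref{Agmon} (c).
\end{proof}

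\begin{lemma}\label{density}
On bounded sets, $\rho\le Cr^{-2}$ and $\mathsf v\le Cr^{-2}$. If $\ell=1/n$, then $\rho\le Ctn^2$ in $U$. For $\sigma^{-1}\le y\le4n^{-1/2}$ we have $\rho\ge cy^{-2}$.
\end{lemma}
\begin{proof}
Let $\check\rho=\rho/\omega$, so that $\Delta\log\check\rho=\mathsf v-\Delta V_\ell$. In \eqref{v}, split $1/(x-z)$ by a cutoff at distance $cr(x)$ from $x$. For the far part use Lemma \ref{palm}. For the near part use Lemma \ref{Agmon} (d) and the bound $\rho^x(z)\le C(|z-x|/r(x))^{2b}\sup\check\rho$, which follows from $\rho^x\le2\rho$ and the sub-mean value inequality. This gives, for any fixed small $c$,
\begin{align}\label{vrho}
\mathsf v(x)\le C\sup_{D(x,cr(x))}\check\rho .
\end{align}

\emph{Upper bounds.} If $\omega$ is constant on $D(x,cr(x))$, Lemmas \ref{upper} and \ref{field} give $\rho,\mathsf v\le Cr^{-2}$ at $x$. This leaves the case where $\ell=1/n$ and $x$ is within $O(1/n)$ of $\Gamma$. By \eqref{vrho} it suffices to prove that $\check\rho\le Cn^2$ on $\{y\le1/n\}\supset U$. Since $\log\check\rho$ is subharmonic in $U\setminus\Sigma$, its maximum over this set is attained within $O(1/n)$ of $\Gamma$. Take a disk of radius $C/n$ around the maximum point. On this disk $\Delta\log\check\rho\ge-Cn^2$, and on its part $y\ge1/n$, which is a fixed fraction of it, $\check\rho\le Cn^2$. The sub-mean value inequality gives the claim.

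\emph{Lower bound.} Extend $\tau$ smoothly across $\Gamma$, and let $U'=\{\tau>-c\}$ be a small neighborhood of $\overline U$. Choose $j\in C^{1,1}(\R)$ with $j(s)=\dist(s,[0,\ell])$ outside $[0,\ell]$, and with $|j|\le\sigma^{-1}$, $|j'|\le1$, $|j''|\le C\sigma$ on $[0,\ell]$. For a large constant $K$, put $h=(K/\sigma+j(\tau))^{-2}$. Then
\[
\Delta\log h=2h\,j'^2|\nabla\tau|^2-2\sqrt h\,\big(j''|\nabla\tau|^2+j'\Delta\tau\big).
\]
This is at least $ch$ in $U\setminus\Sigma$, at least $-C\sigma^2/K$ in $\Sigma$, and at least $ch-C$ in $U'\setminus U$. Hence $\Delta(V_\ell+\log h)\ge ch$ in $U'$.

Let $u=\log(\check\rho/h)$ attain its minimum over $\overline{U'}$ at $x$. Near $\partial U'$ we have $u\ge0$ by Lemmas \ref{local} and \ref{bulk}, so we may assume $D(x,cr(x))\subset U'$. The upper bounds give $|\Delta u|\le Cr^{-2}$. By Harnack's inequality, $u\le u(x)+C$ on half of this disk. Then \eqref{vrho} gives $\Delta u\le(Ce^{u(x)}-c)h$ near $x$. Since $x$ is a minimum, $u(x)\ge-C$. Thus $\check\rho\ge ch$ in $U'$.
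\end{proof}

\subsection{An improved Hardy inequality}

\begin{lemma}\label{hardy}
There are $K,c_0>0$ such that, with $\hat y=y+K/\sigma$, every test field satisfies
\[
4\cQ(Y)\ge\Big(\frac14+c_0\Big)\big\|\one_{K/\sigma\le y\le n^{-1/2}}\,Y/\hat y\big\|^2 .
\]
\end{lemma}
\begin{proof}
Use Lemma \ref{Agmon} (a) with $\check V=V_\ell$. Let $e_z=\sqrt{p^z}$, a unit vector in $L^2(\C^{n-1})$. For $z\in\Omega$ we have $\psi(z)=\sqrt{\rho(z)}\,|Y(z,\cdot)|\,e_z$, and so $\dist(\psi(z),\R e_z)^2\le\rho(z)\Var^zY(z,\cdot)$. Let $\mathcal C=\{0<y<4n^{-1/2}\}$. By Lemma \ref{palm}, the terms $j\ge2$ of $\cQ(Y)$ add up to at least $c\int_{\mathcal C}\hat y^{-2}\dist(\psi,\R e_z)^2$.

Write $\psi=\sqrt{\hat y}\,\Phi$ on $\mathcal C$. Integrating by parts, and dropping the positive term on the outer boundary, we get
\[
\int_{\mathcal C}|\nabla\psi|^2\ge\int_{\mathcal C}\hat y|\nabla\Phi|^2+\Big(\frac14-O(n^{-1/2})\Big)\int_{\mathcal C}\frac{|\psi|^2}{\hat y^2}-\frac\sigma{2K}\int_\Gamma|\psi|^2 .
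\]
For large $K$, the last term is absorbed by the contribution of $\Sigma$, by \eqref{weakhardy}.

Cover $\{K/\sigma\le y\le n^{-1/2}\}$ by boxes $B$ of the form $y_0\le y\le2y_0$ over an arc of length $K_1y_0$, with $y_0$ dyadic. By Lemma \ref{density} we can fix $K_1$ so that $\rho(B)\ge2$. Let $B^*$ be the $y_0/4$-neighborhood of $B$; these sets have bounded overlap. Write $\av$ for the average over $z\in B^*$. It suffices to prove
\[
\av\big(y_0^2|\nabla\Phi|^2+\dist(\Phi,\R e_z)^2\big)\ge c\av|\Phi|^2 .
\]
By the Poincar\'e inequality we may take $\Phi$ to be a constant nonnegative unit vector $e$. Then $|e_z-e|^2\le2\dist(e,\R e_z)^2$, so we must show that $\av|e_z-e|^2\ge c$.

Fix $\eta\in\C^{n-1}$ with a point $z_*\in B$. The function $\log(p^z(\eta)/|z-z_*|^{2b})$ has Laplacian in $z$ at least $-\mathsf v\ge-Cy_0^{-2}$ on $B^*$. Hence
\[
e_z(\eta)^2\le C\Big(\frac{|z-z_*|}{y_0}\Big)^{2b}\av e_z(\eta)^2\qquad\text{for }|z-z_*|\le y_0/8 .
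\]
So $z\mapsto e_z(\eta)$ is less than half of its quadratic mean on a fixed fraction of $B^*$. It therefore cannot be close to a constant, that is, $\av(e_z(\eta)-e(\eta))^2\ge c\av e_z(\eta)^2$. Integrate over all such $\eta$ and use $\rho\le Cy_0^{-2}$:
\[
\av|e_z-e|^2\ge c\int_B\rho(z)\,\mathbb P^z(\#B\ge1)\,d^2z=c\,\E\big[\#B\,\one_{\#B\ge2}\big]\ge c(\rho(B)-1)\ge c .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{layer}}
\emph{Step 1: the wall can be softened.} Fix $\alpha\in(\frac12,1)$ with $\alpha^2<\frac14+c_0$. Let $\phi=-\alpha\log(\sqrt n\,\hat y)$ for $K/\sigma\le y\le n^{-1/2}$, continued by constants on both sides. When $t=1$, add $c_1\sigma\min\{\tau,\ell\}$ to $\phi$ in $U$. For small $c_1$, Lemmas \ref{hardy} and \ref{Agmon} (a) show that Lemma \ref{Agmon} (b) applies with a fixed $\theta<1$. Let $F=\sum f_1(z_j)$. Since $|f_1|\le Cny^2$, Lemma \ref{density} gives $\|e^\phi f_1\|\le Cn^{1/4+C\epsilon}$.

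On the first part of the path, $e^{-\phi}\le Cn^{-\alpha/2}$ in $U$, so
\[
|t\partial_t\E F|=|\Cov(F,\#U)|\le Cn^{\frac14+C\epsilon-\frac\alpha2}\min\{n,tn^2\}^{1/2}.
\]
On the second part, $|\ell\partial_\ell V_\ell|=\frac12(\sigma\min\{\tau,\ell\})^2\one_U$. Since $\rho\le C\sigma^2$ in $\Sigma$ and $\rho(U\setminus\Sigma)\le C\sigma$, we have $\|e^{-\phi}\ell\partial_\ell V_\ell\|\le C(\sqrt n/\sigma)^\alpha\sqrt\sigma$. Hence
\[
|\ell\partial_\ell\E F|\le Cn^{\frac12+C\epsilon}\,\ell^{\frac12(\alpha-\frac12)} .
\]
Because $\alpha>\frac12$, the total change of $\E F$ along the path is $O(n^{1/2-\delta})$ when $\epsilon$ is small.

\emph{Step 2: the flat interface.} The gas in Remark \ref{rem:kappa} is screened on collars of width comparable to $L$ inside its disk. To see this, continue its potential subharmonically by taking the maximum with $C\Lambda L^2\log(|z|/L)$, and use the latter alone for $|z|\ge2L$. Apply Lemma \ref{local} and (L3) along dyadic values of $L$. This shows that $R_\Lambda$ exists. It also shows that $R_\Lambda(t)$ differs from the density at finite $L$ by $O(L^{-K})$ for every $K$, if $t\le L/4$ and $\Lambda$ is at most a fixed power of $L$. In the same way the central density of the radial gas in the proof of Lemma \ref{bulk} converges faster than any power of $L$, and its limit is $\lim a_0=1$. Comparing the two gases on $D(it,t/2)$ gives $R_\Lambda(t)-1=O(t^{-K})$ for every $K$, uniformly for $t\ge\Lambda^\epsilon$.

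\emph{Step 3: the soft wall is locally flat.} Take the weight $w_{\ell_*,1}$ and $x\in\Gamma$. Center at $x$, rescale by $\sqrt{m(x)}$, and rotate so that the outward normal points upwards. For $|\zeta|\le L=n^{3\epsilon}$,
\[
V_{\ell_*}=\re H+\pi b|\zeta|^2+\Lambda(\im\zeta)_-^2+O(\Lambda L^3n^{-1/2}),\qquad\Lambda=\Lambda(x)=\frac{n|\nabla\tau(x)|^2}{2\ell_*m(x)}\asymp n^{1/10}.
\]
We argue as in Lemma \ref{bulk}, with the flat interface as the reference gas. Its density is $O(\Lambda)$ by Lemma \ref{upper}. So the rescaled density at $it$, $0\le t\le L/4$, is $R_\Lambda(t)+O(\Lambda^3L^5n^{-1/2})$. Insert $f=\frac12\Delta f(x)y^2+O(ny^3)$ and integrate in normal coordinates. Together with Steps 1 and 2, this gives for the hard wall
\begin{align}\label{JLambda}
\int_\Omega f_1(\rho-m)\,d^2z=\frac12\int_\Gamma J(\Lambda(x))\frac{\Delta f(x)}{\sqrt{m(x)}}\,|dx|+O(n^{\frac12-\delta}).
\end{align}
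The left-hand side does not depend on $\ell_*$. Apply \eqref{JLambda} to one rotation-invariant family of models, with $\Delta f=n$ on $\Gamma$. It shows that $J(\Lambda')-J(\Lambda)=O(\Lambda^{-\delta'})$ for $\Lambda\le\Lambda'\le2\Lambda$, with $\delta'>0$. Hence $J$ exists and $J(\Lambda)=J+O(\Lambda^{-\delta'})$. Substituting this in \eqref{JLambda} finishes the proof.\qed

\section{Deformation of the hole}\label{sec:def}

For a spherical model, write $V=2b\int\log|\cdot-z|\,m\,d^2z+c_V$ and $\kappa=-4\pi bJ$, as in \eqref{kappa}. Define
\begin{align*}
\mathcal E&=-b\iint\log|z-z'|\,dM\,dM-nc_V,\qquad\mathcal S=-\Big(1-\frac b2\Big)\int_\Omega m\log m-(2-b)\int_\Gamma\lambda\log\lambda,\\
\mathcal L(U,V)&=\mathcal E+\mathcal S+\kappa\int_\Gamma\sqrt m,\qquad\mathcal R(U,V)=\log Z_n(e^{-V}\one_\Omega)-\mathcal L(U,V).
\end{align*}

\begin{proposition}\label{deform}
Suppose that two spherical models have the same $n$, the same $m$ outside a fixed bounded set, and the same mass $m(U)$. Then their values of $\mathcal R$ differ by $O(n^{1/2-\delta})$ for some $\delta>0$.
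\end{proposition}
\begin{proof}
\emph{Step 1: the transport.} Move one hole onto the other by a compactly supported isotopy, and interpolate linearly between the pulled-back densities. This gives a smooth path of models along which $m(U)$ is constant. We may take $c_V=0$. A dot denotes the derivative along the path.

Choose a velocity field $v$ on $\Gamma$ that transports both $\Gamma$ and $\lambda|dz|$. Extend it to a smooth compactly supported field such that $\db v$ is flat on $\Gamma$, meaning that it vanishes there to infinite order. The function $\varsigma=\dot m+\operatorname{div}(mv)$ has integral zero over $\Omega$. By Borel's lemma there is a smooth $f$ of bounded support on $\Omega$ such that $f=|\nabla f|=0$ on $\Gamma$ and $\Delta f-4\pi b\varsigma$ is flat on $\Gamma$. This difference has integral zero and $\Omega$ is connected. So it is the divergence of a field of bounded support that is flat on $\Gamma$. After correcting $v$ accordingly, $\Delta f=4\pi b\varsigma$ on $\Omega$. Then $f=2b\int_\Omega\log|\cdot-z|\,\varsigma\,d^2z$. The functions $v$ and $f/n$ are bounded in every $C^k$.

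\emph{Step 2: the derivative of the free energy.} Let $\mathsf H(z,z')=(v(z)-v(z'))/(z-z')$. On $\Omega$ we have $V=2b\int\log|\cdot-z|\,dM$, so the derivative of $V$ along the flow is $2b\re\int\mathsf H(\cdot,z)\,dM+f$. Also $\dot{\mathcal E}=-b\re\iint\mathsf H\,dM\,dM-\int f\,dM$. Changing variables by the flow in $Z_n$ gives
\begin{align}\label{ward}
(\log Z_n-\mathcal E)^{\displaystyle\cdot}=2\re\int\partial v\,\rho+b\re\E\iint_{z\ne z'}\mathsf H\,d\xi\,d\xi-\int_\Omega f(\rho-m).
\end{align}
Let $u=z-z'$ and $x=(z+z')/2$. Then $\mathsf H=\mathsf H'+\frac{\bar u}u\mathsf H''$, where $\mathsf H'$ and $\mathsf H''$ are the averages of $\partial v$ and $\db v$ over the segment $[z,z']$. Put $\mathsf H_2=\chi(n^\epsilon|u|)\frac{\bar u}u\mathsf H''$ and $\mathsf H_1=\mathsf H-\mathsf H_2$.

The kernel $\mathsf H_1$ is smooth on $\hat\C^2$, its $C^k$ norm is $O(n^{k\epsilon})$, and it equals $\partial v$ on the diagonal. Expand it in products of spherical harmonics and use Lemma \ref{fluct}. This gives $\E\iint_{z\ne z'}\mathsf H_1\,d\xi\,d\xi=-\int\partial v\,\rho+O(n^{C\epsilon})$.

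On $\Omega^2$, the kernel $\mathsf H_2$ is negligible when $x$ is within $3n^{-\epsilon}$ of $U$, because $\db v$ is flat. Elsewhere it is integrated against $\rho_2^T+(\rho-m)^{\otimes2}$, and Lemma \ref{bulk} applies. We have $\mathsf H''=\db v(x)+O(|u|^2)$, and $\bar u/u$ has mean zero on circles. So the contribution of $\mathsf H_2$ is $O(n^{C\epsilon})$. Using Lemma \ref{fluct} once more, the first two terms on the right of \eqref{ward} add up to $(2-b)\re\int\partial v\,dM+O(n^{C\epsilon})$.

Area is stretched at the rate $2\re\partial v$, and length on $\Gamma$ at the rate $\re\partial v$. Hence
\begin{align}\label{stretch}
\dot{\mathcal S}=(2-b)\re\int\partial v\,dM-\Big(1-\frac b2\Big)\int_\Omega\varsigma\log m,\qquad
\Big(\int_\Gamma\sqrt m\Big)^{\displaystyle\cdot}=\frac1{8\pi b}\int_\Gamma\frac{\Delta f}{\sqrt m}.
\end{align}
By Green's formula,
\begin{align}\label{remainder}
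(\log Z_n-\mathcal E-\mathcal S)^{\displaystyle\cdot}=-\int_\Omega f\Big(\rho-m-\frac{2-b}{8\pi b}\Delta\log m\Big)+O(n^{C\epsilon}).
\end{align}

\emph{Step 3: conclusion.} Formula \eqref{remainder} also holds for a constant path with $U=\emptyset$, for any smooth compactly supported $f/n$, and $v=\nabla f/(4\pi bm)$. Its left-hand side is then zero. Choose $m$ so that the three functions in \eqref{bulkrho} are linearly independent on a disk, for instance with $m$ proportional to $1+(\re z)^2$ there. Three choices of $f$ then determine $na_0,a_1,a_2$ up to $O(n^{-1+C\epsilon})$. These numbers do not depend on the model. So in every model the bracket in \eqref{remainder} is $O(n^{-1+C\epsilon})$ for $y\ge n^{-1/2+2\epsilon}$. By Proposition \ref{layer}, the right-hand side of \eqref{remainder} is therefore $-\frac J2\int_\Gamma\Delta f/\sqrt m+O(n^{1/2-\delta})$. By \eqref{stretch}, $\dot{\mathcal R}=O(n^{1/2-\delta})$.
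\end{proof}

The potential of $M-m$ vanishes on $\Omega$. Therefore $\mathcal A(U,V):=\mathcal L(U,V)-\mathcal L(\emptyset,V)$ depends only on $V|_{\overline U}$:
\begin{align}\label{A}
\mathcal A(U,V)=-\frac12\Big(\int_\Gamma V\lambda-\int_UVm\Big)+\Big(1-\frac b2\Big)\Big(\int_Um\log m-2\int_\Gamma\lambda\log\lambda\Big)+\kappa\int_\Gamma\sqrt m .
\end{align}
For large real $N$, define $\mathcal G(N)=\log\mathbb P(\#\D=0)-\mathcal A(\D,bN|z|^2)$ in the gas $(e^{-bN|z|^2},\lfloor4N\rfloor)$. This gas is screened around $\overline\D$, and $\mathcal G$ is right-continuous.

\begin{corollary}\label{G}
In every spherical model with $U\ne\emptyset$,
\[
\mathcal R(U,V)-\mathcal R(\emptyset,V)=\log\frac{Z_n(e^{-V}\one_\Omega)}{Z_n(e^{-V})}-\mathcal A(U,V)=\mathcal G(m(U))+O(n^{\frac12-\delta}).
\]
\end{corollary}
\begin{proof}
Let $N=m(U)$. By (E), we can complete both $V$ near $\overline U$ and $bN|z|^2$ near $\overline\D$ to spherical models with the same number of points and the same density near $\infty$. By (L1), this changes the logarithms of the two hole probabilities negligibly. Apply Proposition \ref{deform} with and without the holes.
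\end{proof}

\section{A covering argument: proof of Theorem \ref{main}}\label{sec:cov}

\begin{proposition}\label{linear}
There are $p_\beta\in\R$ and $\delta>0$ such that $\mathcal G(N)=p_\beta N+O(N^{1/2-\delta})$.
\end{proposition}

Fix an integer $k\ge2$ and put $\gamma=(k-1)(2-b)$. Fix a real $\varphi\in C_c^\infty(D(-1,\frac12))$ with $\int_\D\Delta\varphi=4\pi$. For $s\in[0,s_0]$, with $s_0$ small, let
\[
V_s=bN(|z|^2+s\varphi),\qquad E=\overline{D(-1,2+N^{-1/4})}\setminus\D,\qquad w=e^{-V_s}\one_E .
\]
The set $E$ meets the positive real axis only in $[1,1+N^{-1/4}]$. Let $n=\lceil CN\rceil$ with $C$ large, and for $a\ge0$ put
\[
W_a(z)=|kz^{k-1}|^{2-b}\,w(z^k+a).
\]

\begin{lemma}\label{cover}
We have $\log Z_{kn}(W_0)=k\log Z_n(w)+O(N^{1/4})$.
\end{lemma}
\begin{proof}
\emph{Step 1: moving the branch point.} Let $a\notin\{1,1+N^{-1/4}\}$. As $a$ varies, move the points with the velocity $v=-z^{1-k}/k$, which keeps $z^k+a$ fixed. We have $(v(z)-v(z'))/(z-z')=\frac1k\sum_{i=1}^{k-1}z^{-i}z'^{\,i-k}$. With $S_i=\sum_jz_j^{-i}$, the Jacobian, the factor $|z|^\gamma$ and the interaction give
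\[
\partial_a\log Z_{kn}(W_a)=\frac1k\re\E\Big[2(k-1)S_k-\gamma S_k+b\sum_{i=1}^{k-1}(S_iS_{k-i}-S_k)\Big]=\frac bk\re\sum_{i=1}^{k-1}\E[S_iS_{k-i}].
\]
When $a\in E$, this is justified by cutting off $v$ near $0$, since $\gamma+2>k$. By rotational symmetry, $\E S_i=0$ for $0<i<k$. Let $d(a)=\dist(a,\partial E)$ if $a\notin E$, and $d(a)=\min\{\dist(a,\partial E),N^{-1/2}\}$ if $a\in E$. Lemma \ref{field} with $r=c\,d(a)^{1/k}$ bounds the derivative by $C/d(a)$.

Near the two exceptional values of $a$ we use a cruder bound. By (B), applied to the set $\{z^k+a\in E\}$, we have $\rho\le N^C|z|^\gamma$ there. The boundary of this set moves with speed at most $|z|^{1-k}$, and $\gamma\ge k-1$. Differentiating the weight and the domain directly shows that the derivative is $O(N^C)$. Altogether, for each fixed $K$,
\[
\log Z_{kn}(W_{n^K})-\log Z_{kn}(W_0)=O(N^{1/4}).
\]

\emph{Step 2: separated clusters.} For $a=n^K$ with $K\ge3$, the support of $W_a$ consists of $k$ small pieces near the $k$th roots of $-a$. Suppose that they contain $n+j_1,\dots,n+j_k$ points, and use $z^k+a$ as the variable in each piece. Up to factors $1+O(1/a)$, distances within a piece are divided by $ka^{1-1/k}$, and distances between pieces are those between the roots. The product of the distances from one root to the others is also $ka^{1-1/k}$. Collecting these factors gives
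\[
Z_{kn}(W_a)=\sum_{j_1+\dots+j_k=0}e^{O(1+|j|^2)}a^{-b|j|^2}\prod_{i=1}^kZ_{n+j_i}(w).
\]
The inequality $\mathsf g(x,-x)\le2$ for $l+1$ points, with $x=10l$, gives $Z_{l+1}(w)Z_{l-1}(w)\le Cl^2Z_l(w)^2$. Hence the product is at most $(Cn)^{|j|^2}Z_n(w)^k$. For large $K$ the sum is therefore comparable to $Z_n(w)^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $A=\overline{D(-1,2)}$. Its preimage $\tilde A$ under $z^k$ is a closed smooth Jordan domain. On its support, $W_0=e^{-\tilde V_s}$ with $\tilde V_s(z)=V_s(z^k)-(2-b)\log|kz^{k-1}|$. For $|z|^k<\frac12$ this function is radial and independent of $s$; modify it there to be smooth with Laplacian comparable to $N$. By (E), complete $V_s$ near $A$ and $\tilde V_s$ near $\tilde A$ to spherical models with hole $\D$, in such a way that only the term containing $\varphi$ depends on $s$. Quantities of the second model carry a tilde. The masses of the holes are
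\[
N_s=(1+s)N,\qquad\tilde N_s=kN_s-\frac\gamma{2b}.
\]
Apply (L2) on collars of width $cN^{-1/4}$ around $A$ and $\tilde A$. Up to negligible errors, the increments in $s$ of $\log Z_n(w)$ and $\log Z_{kn}(W_0)$ are those of the two spherical models. By Corollary \ref{G}, and Proposition \ref{deform} for $U=\emptyset$, these are the increments of $\mathcal L+\mathcal G(N_s)$ and $\tilde{\mathcal L}+\mathcal G(\tilde N_s)$, up to $O(N^{1/2-\delta})$.

We claim that $\partial_s(\tilde{\mathcal L}-k\mathcal L)=O(1)$. On $\tilde A\setminus\D$ and on the unit circle respectively,
\[
\tilde m=|kz^{k-1}|^2m(z^k),\qquad\tilde\lambda=k\lambda(z^k)-\frac\gamma{4\pi b}.
\]
So the terms containing $\kappa$ cancel exactly. Let $I$ be the mean of $bN\varphi$ over the unit circle. Since $\partial_s\mathcal E=-\int\partial_sV_s\,dM$, we get $\partial_s(\tilde{\mathcal E}-k\mathcal E)=\gamma I/(2b)$. The measure $\partial_s\tilde M$ has mass zero. Its potential $2b\int\log|\cdot-z|\,d(\partial_s\tilde M)$ is harmonic in $\D$ and equals $bN\varphi(z^k)$ on the circle, so it equals $I$ at $0$. Hence
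\[
\partial_s(\tilde{\mathcal S}-k\mathcal S)=-(2-b)\int\log|kz^{k-1}|\,d(\partial_s\tilde M)+O(1)=-\frac{\gamma I}{2b}+O(1).
\]
This proves the claim.

Put $\theta=(2-b)/(2b)$, so that $\tilde N_s-\theta=k(N_s-\theta)$, and let $G(x)=\mathcal G(x+\theta)$. By the claim and Lemma \ref{cover}, the function $G(kx)-kG(x)$ varies by $O(x^{1/2-\delta})$ on $[x,(1+s_0)x]$, for some $\delta=\delta_k\in(0,\frac14]$. Summing over a geometric sequence of such intervals gives
\[
G(kx)=kG(x)+O_k(x^{\frac12-\delta_k}).
\]
The case $k=2$ shows that $P(x)=\lim_{j\to\infty}G(2^jx)/(2^jx)$ exists, and that $G(x)=xP(x)+O(x^{1/2-\delta_2})$. The general case gives $P(kx)=P(x)$ for every $k$. So $P$ equals a constant $p_\beta$ on the positive rationals. Since $G$ is right-continuous, $G(x)=p_\beta x+O(x^{1/2-\delta_2})$ for all large real $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U_1,\dots,U_l$ be the components of $U$. Write $\mathcal P_n$ as the product over $i$ of the probability that $U_i$ is empty, given that $U_1,\dots,U_{i-1}$ are. Each of these conditioned gases is screened on a fixed thin collar around $\overline{U_i}$, with $\check V=bn\check Q$. By (E) and (L1), the logarithm of the $i$th factor may be computed in a spherical model with $V=bnQ$ near $\overline{U_i}$, up to a negligible error. By Corollary \ref{G} and Proposition \ref{linear}, it equals
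\[
\mathcal A(U_i,bnQ)+p_\beta\,n\mu(U_i)+O(n^{\frac12-\delta}).
\]
Insert $m=n\varrho$, $\lambda=n\nu'$ and $b=\beta/2$ in \eqref{A}, and sum over $i$. This proves (i), with $\kappa_\beta=\kappa$. The spherical ensemble is itself a spherical model without a hole, with $V=b(n-1+2/b)\log(1+|z|^2)$, so the same argument proves (ii).
\end{proof}

\end{document}
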